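\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\CH}{\mathbb{CH}^3}
\newcommand{\Eis}{\mathcal{E}}
\newcommand{\ol}{\overline}

\begin{document}

\title{Existence of negatively curved metrics for some \\ surface bundles over surfaces}
\author{Claude}
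\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For every $g\geq 2$ we construct a closed $4$-manifold of negative sectional curvature that fibers over a surface with fiber of genus $g$. This answers a question of Fisher recorded by Kent and Leininger. Our metrics even have negative curvature operator. The monodromies are surface subgroups of mapping class groups that admit injective boundary maps in the sense of Durham, Hagen, and Sisto.
\end{abstract}

\section{Introduction}

Let $S=S_g$ be a closed, connected, oriented surface of genus $g\geq 2$, with mapping class group $\Mod(S)$. A \textit{surface bundle over a surface} is a smooth oriented fiber bundle
\[ S \longrightarrow X \longrightarrow B \]
whose base $B$ is a closed oriented surface. It is determined by its monodromy $\phi:\pi_1(B)\rightarrow \Mod(S)$.

Thurston proved that a surface bundle over the circle is hyperbolic exactly when its monodromy is pseudo-Anosov. The search for a counterpart over larger bases is one of the main reasons to study convex cocompact and geometrically finite subgroups of $\Mod(S)$. By work of Farb and Mosher \cite{FM} and Hamenst\"adt \cite{Ham}, the group $\pi_1(X)$ is Gromov hyperbolic if and only if $\phi$ is injective with convex cocompact image. Durham, Hagen, and Sisto \cite{DHS} proposed to define geometric finiteness through maps to the hierarchically hyperbolic boundary $\partial\Mod(S)$. The most flexible known source of subgroups, embeddings of right-angled Artin groups, behaves poorly in both respects. Mousley \cite{Mousley} showed that such embeddings can fail to have boundary maps, and the closed surface subgroups they provide are never purely pseudo-Anosov \cite{CLM}.

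In this paper we address the geometric question behind this theory. Kent and Leininger \cite[Section 1.1]{KL} attribute it to Fisher, and find it implicit in work of Reznikov from 1993.

\begin{question} \label{mainq}
Is there a surface bundle over a surface whose total space admits a Riemannian metric of negative sectional curvature?
\end{question}

We show that the answer is yes, for every fiber genus $g \geq 2$.

\begin{theorem} \label{thm:main}
For every $g\geq 2$ there is an $S_g$-bundle $X\rightarrow B$ over a closed oriented hyperbolic surface such that $X$ admits a smooth Riemannian metric with negative curvature operator. In particular, all sectional curvatures of this metric are negative.
\end{theorem}

The closest earlier result is due to Kent and Leininger \cite{KL}. For $g\geq 4$ they constructed the first aspherical surface bundles over surfaces whose fundamental groups contain no $\Z^2$. Dowdall, Durham, Leininger, Russell, and Sisto \cite{DDLRS} recently found bundles with injective monodromy and hierarchically hyperbolic fundamental group. Both papers leave open whether $\pi_1(X)$ can be Gromov hyperbolic. Question \ref{mainq} asks for more than that: in general, a closed aspherical manifold with hyperbolic fundamental group need not be negatively curved \cite{DJ}. We construct the metric directly, and the coarse statements follow from it.

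\begin{corollary} \label{cor:boundary}
Let $X\rightarrow B$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item The monodromy $\phi:\pi_1(B)\rightarrow\Mod(S_g)$ is injective and has convex cocompact image. For any hierarchically hyperbolic structure on $\pi_1(B)$, it extends continuously to an injective map $\partial\pi_1(B)\rightarrow\partial\Mod(S_g)$.
\item The inclusion $\pi_1(S_g)\rightarrow\pi_1(X)$ extends continuously to a surjection $S^1\rightarrow S^3$ of Gromov boundaries.
\end{enumerate}
\end{corollary}

Theorem \ref{thm:main} combines two independent results. The first is a general criterion (Theorem \ref{thm:criterion}). Suppose that a closed hyperbolic surface parametrizes a family of Euclidean cone spheres, and that the vectors between cone points are linear functions on the hyperboloid $\Hy\subset\R^{2,1}$. When the fibers are very small, the total space looks locally like a thin neighborhood of $\Hy$ in $\mathbb{H}^4$. The obstruction to gluing these local models to the order we need lies in a cohomology group that vanishes. As a result, every fiberwise branched cover whose cone angles all exceed $2\pi$ is negatively curved.

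The second result (Theorem \ref{thm:family}) is that such a family exists. By work of Deligne and Mostow \cite{DM} and Thurston \cite{Thurston}, the moduli space of spheres with six cone points of angle $4\pi/3$ is a quotient of the complement of a hyperplane arrangement in complex hyperbolic $3$-space. We write down a real hyperbolic $3$-space that misses all the hyperplanes, and take a closed totally geodesic surface in its quotient.

Section \ref{sec:background} collects the results that we quote. Section \ref{sec:lemmas} contains three lemmas, including the curvature computation. We prove the criterion in Section \ref{sec:criterion}. In Section \ref{sec:family} we construct the family and deduce Theorem \ref{thm:main}, and in Section \ref{sec:boundary} we prove Corollary \ref{cor:boundary}.

\medskip

\noindent\textbf{Remark:} Several of the ideas have earlier sources. Agol suggested looking for purely pseudo-Anosov surface groups among totally geodesic surfaces that avoid the singular locus of a complex hyperbolic moduli space; see \cite[Section 4.3]{Reid} and \cite[Section 1.1]{KL}. Section \ref{sec:family} carries out this suggestion. Other real forms of the same ball quotient, which do meet the hyperplanes, were studied by Allcock, Carlson, and Toledo \cite{ACT}. Our criterion is an approximate, four-dimensional analogue of the regeneration of hyperbolic cone $3$-manifolds from collapsed structures \cite{Hodgson,HPS,Porti,Danciger}. The smoothing of cone angles larger than $2\pi$ follows Gromov and Thurston \cite{GT}. Our metrics are far from having constant curvature, and we do not decide whether a surface bundle over a surface can be real hyperbolic (see Remark \ref{rem:SW}).

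\section{Background} \label{sec:background}

Here we fix conventions and state the known results that the proofs use.

\medskip

\noindent\textbf{Notation:} We put $\omega=e^{2\pi i/3}$, $\Eis=\Z[\omega]$, and $\theta=1+2\omega=i\sqrt3$. Products of $1$-forms are symmetric products. For a complex function $z=z_1+iz_2$ we write $|dz|^2=dz_1^2+dz_2^2$. The Laplacian $\Delta$ is the trace of the Hessian.

\subsection{The curvature operator}

In local coordinates, the curvature tensor of a Riemannian metric $G$ is
\begin{equation} \label{eq:curvature}
R_{\alpha\beta\gamma\delta}=\tfrac12\left(\partial_\beta\partial_\gamma G_{\alpha\delta}+\partial_\alpha\partial_\delta G_{\beta\gamma}-\partial_\alpha\partial_\gamma G_{\beta\delta}-\partial_\beta\partial_\delta G_{\alpha\gamma}\right)+P_{\alpha\beta\gamma\delta},
\end{equation}
where $P$ is quadratic in the first derivatives of $G$, with coefficients linear in $G^{-1}$. With this sign convention, $R(v,v',v,v')$ is the sectional curvature of the plane with orthonormal basis $v,v'$. The tensor $R$ defines a symmetric bilinear form on $\bigwedge^2$ of each tangent space. We say that $G$ has \textit{negative curvature operator} if this form is everywhere negative definite. Evaluating on decomposable bivectors shows that the sectional curvatures are then negative.

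\subsection{Linear functions and Killing fields} \label{subsec:linear}

Throughout, $B$ is a closed, connected, oriented hyperbolic surface with metric $g_B$. We view $\Hy$ as one sheet of the hyperboloid of vectors of norm $-1$ in $\R^{2,1}$. A real or complex function $\ell$ on an open subset of $B$ is \textit{linear} if it is locally the restriction to $\Hy$ of an $\R$-linear function on $\R^{2,1}$. Unit speed geodesics of the hyperboloid satisfy $\ddot x=x$, so a linear function satisfies
\begin{equation} \label{eq:hess}
\Hess \ell=\ell\, g_B.
\end{equation}

Let $\mathcal K$ be the sheaf of local Killing fields on $B$. It is a local system with fiber $\mathfrak{so}(2,1)$, and the Killing form identifies it with its dual. A closed hyperbolic surface has no nonzero Killing field, so Poincar\'e duality gives
\begin{equation} \label{eq:vanishing}
H^0(B;\mathcal K)=0 \qquad\text{and}\qquad H^2(B;\mathcal K)=0.
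\end{equation}

\subsection{Six points on the sphere} \label{subsec:DM}

Let $\mathcal M$ be the space of $6$-tuples $p=(p_1,\ldots,p_6)$ of distinct points of $S^2=\CC\cup\{\infty\}$ with $(p_4,p_5,p_6)=(0,1,\infty)$. For $p\in\mathcal M$, let $C_p$ be the compact Riemann surface
\[ v^3=(u-p_1)\cdots(u-p_5). \]
It is a cyclic triple cover of the $u$-sphere, totally ramified over the six points, and $\psi_p=du/v$ is a holomorphic $1$-form on it. Let $H_p\subset H^1(C_p;\CC)$ be the eigenspace of the deck group that contains $[\psi_p]$. The spaces $H_p$ form a local system $H$ of rank $4$ on $\mathcal M$. The Hermitian form $(\alpha,\beta)\mapsto -i\int\alpha\wedge\ol\beta$ on $H$ is flat, has signature $(3,1)$, and is negative on $[\psi_p]$.

Let $\Lambda$ be a free $\Eis$-module with a Hermitian form $h$ whose matrix in some basis is $\operatorname{diag}(-1,1,1,1)$. Put $\Lambda_\CC=\Lambda\otimes_\Eis\CC$, and let $\CH$ be the space of negative lines in $\Lambda_\CC$. A \textit{root} is a vector $r\in\Lambda$ with $h(r,r)=1$. Its \textit{mirror} is the set of negative lines orthogonal to $r$. Let $\mathcal H\subset\CH$ be the union of all the mirrors.

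The period map $p\mapsto\CC[\psi_p]$ identifies $\mathcal M$ with the quotient of $\CH-\mathcal H$ by a finite index subgroup of $\Aut(\Lambda,h)$. This is the case of weights $(\frac13,\ldots,\frac13)$ of the theorem of Deligne and Mostow \cite{DM}; see also \cite{Thurston}, and see \cite{ACT} for the description in terms of $\Lambda$ and its roots. We use the inverse of the period map, in the following form.

\begin{theorem}[\cite{DM,Thurston,ACT}] \label{thm:DM}
There are a finite index subgroup $\Gamma<\Aut(\Lambda,h)$ and a $\Gamma$-invariant holomorphic map $\mu:\CH-\mathcal H\rightarrow\mathcal M$ with the following property. Near each point of $\CH-\mathcal H$ there is a flat isometric trivialization of $\mu^*H$, with fiber $\Lambda_\CC$, that carries $\CC[\psi_{\mu(x)}]$ to the line $x$ for every $x$.
\end{theorem}

\subsection{Convex cocompactness and the boundary of $\Mod(S)$} \label{subsec:cc}

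Let $\mathcal C(S)$ be the curve complex. A finitely generated subgroup of $\Mod(S)$ is convex cocompact if and only if its orbit map to $\mathcal C(S)$ is a quasi-isometric embedding \cite{Ham,KLshadows}.

\begin{theorem}[Farb--Mosher \cite{FM}] \label{thm:FM}
If $X\rightarrow B$ is an $S$-bundle and $\pi_1(X)$ is Gromov hyperbolic, then the monodromy has finite kernel and convex cocompact image.
\end{theorem}

We need two facts about the hierarchically hyperbolic boundary; see \cite{DHS} and \cite[Section 2.8]{Mousley}. First, $\partial\Mod(S)$ contains the Gromov boundary $\partial\mathcal C(S)$, and a sequence $(f_n)$ in $\Mod(S)$ converges to a point of $\partial\mathcal C(S)$ exactly when $(f_n\gamma)$ converges to that point for a fixed curve $\gamma$. Second, if a hyperbolic group is given any hierarchically hyperbolic structure, the resulting compactification is the Gromov compactification \cite[Theorem 4.3]{DHS}.

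\section{Lemmas on symmetric tensors} \label{sec:lemmas}

In this section $\pi:X\rightarrow B$ is a smooth submersion with two-dimensional fibers. We use the same symbols for $g_B$, for functions on $B$, and for their pullbacks to $X$.

A \textit{base field} on an open subset of $X$ is a smooth section $\xi$ of $\pi^*TB$. Using the pullback $\nabla$ of the Levi-Civita connection of $B$, we associate to $\xi$ the symmetric $2$-tensor
\[ D\xi(v,v')=g_B(\nabla_v\xi,\pi_*v')+g_B(\pi_*v,\nabla_{v'}\xi). \]
This is the first variation of $\pi^*g_B$ when the map $\pi$ is varied in the direction $\xi$. It has the following properties.
\begin{enumerate}
\item[(D1)] If $Y$ is a vector field with $\pi_*Y=\xi$, then $D\xi$ is the Lie derivative $\mathcal L_Y g_B$.
\item[(D2)] If $q:X'\rightarrow X$ is a smooth map over $B$, then $q^*D\xi=D(\xi\circ q)$.
\item[(D3)] $D\xi=0$ if and only if $\xi$ is locally the pullback of a Killing field.
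\end{enumerate}
To see (D3), first take $v$ tangent to a fiber. Then $D\xi=0$ gives $\nabla_v\xi=0$, so $\xi$ is locally the pullback of a vector field on $B$. For such a field, $D\xi=0$ is Killing's equation.

For a smooth complex function $z$ on an open subset of $X$, define
\[ k_z=|dz|^2+|z|^2g_B. \]
If $z$ is a coordinate on the fibers, then $g_B+t^2k_z$ is, to order $t^2$, the metric of $\mathbb H^4$ near a totally geodesic plane with normal coordinate $tz$. The first lemma says that translating $z$ by a linear function changes this model only by an infinitesimal diffeomorphism.

\begin{lemma} \label{lem:change}
Let $z'=cz+\ell$, where $c$ is a constant with $|c|=1$ and $\ell$ is a linear function. Then $k_{z'}-k_z=D\xi$ for a base field $\xi$.
\end{lemma}

\begin{proof}
Since $k_{cz}=k_z$, we may assume $c=1$. Write $z=z_1+iz_2$ and $\ell=\ell_1+i\ell_2$. By (\ref{eq:hess}), every smooth real function $\varphi$ satisfies
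\[ D(\varphi\operatorname{grad}\ell_j)=2\,d\varphi\,d\ell_j+2\varphi\ell_j\,g_B. \]
Hence for $\xi=\sum_{j=1}^2(z_j+\frac12\ell_j)\operatorname{grad}\ell_j$ we have
\[ D\xi=\sum_{j=1}^2\left(2\,dz_j\,d\ell_j+d\ell_j^2+(2z_j\ell_j+\ell_j^2)\,g_B\right)=k_{z'}-k_z. \qedhere \]
\end{proof}

The second lemma smooths a Euclidean cone of angle $2\pi\beta>2\pi$, together with the squared distance to its apex.

\begin{lemma} \label{lem:smooth}
Let $\beta>1$ and $r_0>0$. On the plane $\CC$ with coordinate $\eta$ there are a smooth Riemannian metric $m$ and a smooth real function $w$, both invariant under rotations, such that
\begin{enumerate}
\item $m=\beta^2|\eta|^{2\beta-2}|d\eta|^2$ and $w=|\eta|^{2\beta}$ wherever $|\eta|\geq r_0$,
\item the curvature of $m$ is nonpositive, and is negative at $0$, and
\item the Hessian of $w$ with respect to $m$ is positive definite.
\end{enumerate}
\end{lemma}

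\begin{proof}
Write $\eta=re^{i\varphi}$. Choose a smooth nondecreasing function $\tau(r)$ that equals $r^2$ near $0$ and $\beta-1$ for $r\geq r_0/2$. Let $\nu(r)$ be the solution of $r\nu'=\tau$ with $e^{\nu}=\beta r^{\beta-1}$ for $r\geq r_0/2$. Near $0$ it is $r^2/2$ plus a constant, so $m=e^{2\nu}|d\eta|^2$ is smooth. Its curvature is $-e^{-2\nu}\tau'(r)/r$, which gives (2).

Let $\rho$ be the distance from $0$ in the metric $m$. Then $m=d\rho^2+\sigma^2d\varphi^2$, where $\sigma=re^\nu$ and $\sigma_\rho=1+\tau>0$. A function $w$ of $\rho$ has
\[ \Hess w=w_{\rho\rho}\,d\rho^2+w_\rho\,\sigma\sigma_\rho\,d\varphi^2. \]
For $r\geq r_0/2$ we have $d\rho=d(r^\beta)$, so there the function $r^{2\beta}$ has first $\rho$-derivative $2r^\beta>0$ and second $\rho$-derivative $2$. We can therefore choose a smooth function of $\rho$ with positive derivative that equals $\rho$ near $0$ and $2r^\beta$ for $r\geq r_0$. Let $w$ be its antiderivative, normalized so that (1) holds. Near $0$, the function $w$ is $\rho^2/2$ plus a constant, so it is smooth and its Hessian at $0$ is $m$. Elsewhere (3) follows from the displayed formula.
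\end{proof}

\begin{definition} \label{def:admissible}
A smooth symmetric $2$-tensor $k$ on $X$ is \textit{admissible} if every point of $X$ has a neighborhood, identified over $B$ with a product $U\times\Omega$ of an open set $U\subset B$ and a disk $\Omega$, on which
\begin{equation} \label{eq:admissible}
k=m+w\,g_B+D\xi.
\end{equation}
Here $m$ is a Riemannian metric of nonpositive curvature on $\Omega$, the function $w:\Omega\rightarrow\R$ has positive definite Hessian with respect to $m$, and $\xi$ is a base field.
\end{definition}

The last two terms of (\ref{eq:admissible}) vanish on pairs of vectors tangent to a fiber. Thus an admissible tensor restricts to a Riemannian metric on each fiber, given locally by $m$.

\begin{lemma} \label{lem:collapse}
Let $X\rightarrow B$ be a bundle whose fibers are closed connected surfaces of negative Euler characteristic. If $X$ carries an admissible tensor $k$, then $X$ admits a Riemannian metric with negative curvature operator.
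\end{lemma}

\begin{proof}
Let $K\leq0$ and $\Delta$ denote the curvature and the Laplacian of the fibers for the metrics induced by $k$. We first find a smooth function $f$ on $X$ and a constant $c>0$ with
\begin{equation} \label{eq:f}
\Delta f-K\geq c.
\end{equation}
On a single fiber, the average $\ol K$ of $K$ is negative by the Gauss--Bonnet theorem, and we can solve $\Delta f=K-\ol K$. Any smooth extension of this solution satisfies $\Delta f-K>0$ on all nearby fibers. We combine finitely many such extensions using a partition of unity on $B$. Since $\Delta$ commutes with multiplication by functions on $B$, and $X$ is compact, this gives (\ref{eq:f}).

For $\lambda,t>0$ define
\[ G_t=g_B+t^2(1+\lambda t^2f)\,k. \]
Fix a product neighborhood as in Definition \ref{def:admissible} and a compact subset $Z$ of it. We will show that for all sufficiently large $\lambda$, and all $t$ sufficiently small in terms of $\lambda$, the tensor $G_t$ is positive definite and has negative curvature operator on $Z$. Finitely many such sets $Z$ cover $X$, so this will prove the lemma.

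\medskip

\noindent\textbf{Step 1: Removing $D\xi$.} Let $Y$ be the vector field $(\xi,0)$ on $U\times\Omega$, and let $\Phi_s$ be the local flow of $-Y$. Choose a compact neighborhood $Z'$ of $Z$ in $U\times\Omega$. For small $t$, the map $\Phi_{t^2}$ is defined near $Z'$ and $\Phi_{t^2}(Z')\supset Z$. It therefore suffices to study $G=\Phi_{t^2}^*G_t$ on $Z'$. Expanding in powers of $t^2$ and using (D1) and (\ref{eq:admissible}), we obtain
\begin{equation} \label{eq:expansion}
G=(1+t^2w)\,g_B+t^2m+t^4N, \qquad N=e+\lambda fk+O(t^2),
\end{equation}
where $e=\frac12\mathcal L_Y\mathcal L_Yg_B-\mathcal L_Yk$ and the error is measured in the $C^2$ norm. The tensor $e$ depends on neither $\lambda$ nor $t$. Here and below, the constants in $O(\cdot)$ may depend on $\lambda$, but are uniform over $Z'$.

\medskip

\noindent\textbf{Step 2: Computing the curvature.} Fix a point of $Z'$. Choose normal coordinates $x=(x^1,x^2)$ for $g_B$ and $y=(y^3,y^4)$ for $m$, centered at this point. Indices $i,j$ range over $\{1,2\}$ and $a,b$ over $\{3,4\}$. In the rescaled coordinates $(x,\hat y)$, where $\hat y=ty$, the components of $G$ are
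\begin{align*}
G_{ij}&=\big(1+t^2w(\hat y/t)\big)(g_B)_{ij}(x)+t^4N_{ij}(x,\hat y/t),\\
G_{ia}&=t^3N_{ia}(x,\hat y/t),\\
G_{ab}&=m_{ab}(\hat y/t)+t^2N_{ab}(x,\hat y/t).
\end{align*}
On the right, components are taken in the coordinates $(x,y)$. By compactness of $Z'$, they are uniformly bounded at the origin, along with their first two derivatives.

Each derivative in $\hat y$ contributes a factor $t^{-1}$, and the first derivatives of $(g_B)_{ij}$ and $m_{ab}$ vanish at the origin. So at the origin the matrix of $G$ is $I+O(t^2)$, and its first derivatives are $O(t)$. In particular $G$ is positive definite there, and the term $P$ in (\ref{eq:curvature}) is $O(t^2)$. All second derivatives at the origin are $O(t)$, with three exceptions:
\begin{align*}
\partial_x^2G_{ij}&=\partial_x^2(g_B)_{ij}+O(t^2),\\
\partial_{\hat y}^2G_{ij}&=(\partial_y^2w)\,\delta_{ij}+O(t^2),\\
\partial_{\hat y}^2G_{ab}&=t^{-2}\partial_y^2m_{ab}+\partial_y^2N_{ab}.
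\end{align*}
For a symmetric tensor $T$, let $L(T)$ be the value at the origin of
\[ \partial_{y^3}\partial_{y^4}T_{34}-\tfrac12\left(\partial_{y^3}^2T_{44}+\partial_{y^4}^2T_{33}\right). \]
Then $L(m)=K$ by (\ref{eq:curvature}). Since $k_{ab}=m_{ab}$, we also have $L(fk)=fK-\frac12\Delta f$. Applying (\ref{eq:curvature}) to $G$ in the coordinates $(x,\hat y)$ now gives
\begin{equation} \label{eq:blocks}
R_{1212}=-1+O(t),\qquad R_{iajb}=-\tfrac12\,\delta_{ij}(\Hess w)_{ab}+O(t),\qquad R_{3434}=\kappa+O(t),
\end{equation}
where
\[ \kappa=t^{-2}K+L(e)+\lambda\left(fK-\tfrac12\Delta f\right). \]
The remaining components $R_{12ia}$, $R_{1234}$, and $R_{ia34}$ involve none of the three exceptional derivatives, so they are $O(t)$.

\medskip

\noindent\textbf{Step 3: Choosing the constants.} There is a bound $|L(e)|\leq A$, uniform over $Z'$ and independent of $\lambda$ and $t$. Take any $\lambda\geq 2(A+1)/c$, and then take $t$ so small that $t^{-2}+\lambda f-\lambda/2\geq0$. By (\ref{eq:f}) and the inequality $K\leq0$,
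\[ \kappa=\left(t^{-2}+\lambda f-\tfrac\lambda2\right)K-\tfrac\lambda2(\Delta f-K)+L(e)\leq-\tfrac{\lambda c}{2}+A\leq-1. \]
Consider the matrix of $R$ in the basis $\partial_1\wedge\partial_2$, $\partial_i\wedge\partial_a$, $\partial_3\wedge\partial_4$. By Step 2 it differs by $O(t)$ from the block diagonal matrix with blocks
\[ -1,\qquad -\tfrac12\Hess w,\qquad -\tfrac12\Hess w,\qquad \kappa. \]
The eigenvalues of $\Hess w$ have a positive lower bound on $Z'$. Hence $R$ is negative definite at every point of $Z'$ once $t$ is small enough.
\end{proof}

\section{Linear families of cone spheres} \label{sec:criterion}

In this section we prove our criterion for negative curvature. We start by describing the families to which it applies.

Let $E=B\times S^2$, with projection $\pi:E\rightarrow B$. Let $\Sigma_1,\ldots,\Sigma_n\subset E$ be the images of pairwise disjoint smooth sections, and put $E^\circ=E-\bigcup_j\Sigma_j$.

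\begin{definition} \label{def:linear}
A \textit{linear family of cone spheres} over $B$, with angles $2\pi\alpha_1,\ldots,2\pi\alpha_n>0$, consists of such sections and a collection of smooth complex functions, called \textit{flat coordinates}, whose domains form an open cover of $E^\circ$. We require the following.
\begin{enumerate}
\item[(L1)] For each flat coordinate $z$, the map $(\pi,z)$ is a local diffeomorphism to $B\times\CC$. Any two flat coordinates are locally related by $z'=cz+\ell$, where $c$ is a constant with $|c|=1$ and $\ell$ is a linear function.
\item[(L2)] Each $\Sigma_j$ has a neighborhood $T_j$ that is identified over $B$ with a disk bundle of constant radius in a flat Hermitian line bundle, with $\Sigma_j$ as the zero section. If $\zeta$ is the fiber coordinate in a flat unitary trivialization, then every local branch of $\zeta^{\alpha_j}$ on $T_j-\Sigma_j$ is a flat coordinate.
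\end{enumerate}
\end{definition}

We always shrink the $T_j$ so that they are pairwise disjoint. A \textit{branched cover} of the family is a bundle $X\rightarrow B$ with closed connected fibers, together with a smooth map $q:X\rightarrow E$ over $B$ that has two properties. First, $q$ is a finite covering over $E^\circ$. Second, for each small disk $U\subset B$, every component of $q^{-1}(T_j\cap\pi^{-1}U)$ is the product of $U$ with a round disk, with fiber coordinate $\eta$, on which $q$ is given by $\zeta=\eta^d$ for some $d\geq1$. The numbers $2\pi d\alpha_j$ are the \textit{cone angles} of the branched cover.

\begin{theorem} \label{thm:criterion}
Let $X\rightarrow B$ be a branched cover of a linear family of cone spheres over a closed oriented hyperbolic surface. If all its cone angles are greater than $2\pi$, then $X$ admits a Riemannian metric with negative curvature operator.
\end{theorem}

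We assume $n\geq 1$, as the Gauss--Bonnet theorem forces. The proof consists of two propositions. The first glues the local models $k_z$, and is where we use that the fibers of $E$ are spheres.

Let $\mathcal D$ be the sheaf on $E$ of symmetric $2$-tensors that are locally of the form $D\xi$. We stress that $\mathcal D$ is a sheaf on the closed manifold $E$, so its sections are smooth across the $\Sigma_j$. Let $\{U_\iota\}$ be the open cover of $E$ by the domains of the flat coordinates and the sets $T_j$. If $U_\iota$ is the domain of $z$, put $k_\iota=k_z$. If $U_\iota=T_j$, let $k_\iota$ be the tensor on $T_j-\Sigma_j$ given locally by $k_z$ with $z=\zeta^{\alpha_j}$. This is well defined, because changing the branch or the trivialization multiplies $z$ by a constant of modulus one.

\begin{proposition} \label{prop:glue}
There are a smooth symmetric $2$-tensor $k^\circ$ on $E^\circ$ and sections $\delta_\iota\in\mathcal D(U_\iota)$ such that $k^\circ=k_\iota+\delta_\iota$ on $U_\iota\cap E^\circ$ for all $\iota$.
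\end{proposition}

\begin{proof}
Let $\mathcal X$ be the sheaf of base fields on $E$. By (D3) there is an exact sequence of sheaves
\[ 0\longrightarrow\pi^{-1}\mathcal K\longrightarrow\mathcal X\stackrel{D}{\longrightarrow}\mathcal D\longrightarrow0. \]
The sheaf $\mathcal X$ consists of the smooth sections of a vector bundle, so it has no cohomology in positive degrees. The long exact sequence, the K\"unneth formula, and (\ref{eq:vanishing}) give
\[ H^1(E;\mathcal D)\cong H^2(B\times S^2;\pi^{-1}\mathcal K)\cong H^2(B;\mathcal K)\oplus H^0(B;\mathcal K)=0. \]

The intersection of two distinct members of the cover lies in $E^\circ$. By (L1) and Lemma \ref{lem:change}, the difference $k_\iota-k_{\iota'}$ is a section of $\mathcal D$ over $U_\iota\cap U_{\iota'}$. These differences form a \v{C}ech $1$-cocycle. For any open cover, the first \v{C}ech cohomology injects into the first sheaf cohomology, so this cocycle is a coboundary. That is, there are $\delta_\iota\in\mathcal D(U_\iota)$ with $k_\iota-k_{\iota'}=\delta_{\iota'}-\delta_\iota$. The tensors $k_\iota+\delta_\iota$ then agree on overlaps and define $k^\circ$.
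\end{proof}

\begin{proposition} \label{prop:admissible}
Let $X\rightarrow B$ be as in Theorem \ref{thm:criterion}. Then $X$ carries an admissible tensor, and its fibers have negative Euler characteristic.
\end{proposition}

\begin{proof}
Consider $q^*k^\circ$ on $q^{-1}(E^\circ)$. Near any point, a flat coordinate $z$ pulls back to a coordinate on the fibers of $X$. In this coordinate, Proposition \ref{prop:glue} and (D2) show that $q^*k^\circ$ has the form (\ref{eq:admissible}) with $m=|dz|^2$ and $w=|z|^2$. So $q^*k^\circ$ is admissible on $q^{-1}(E^\circ)$.

We now modify it near $q^{-1}(\Sigma_j)$. Let $\eta$ be a coordinate with $\zeta=\eta^d$, and put $\beta=d\alpha_j>1$. For $\eta\neq0$ we have
\[ q^*k^\circ=\beta^2|\eta|^{2\beta-2}|d\eta|^2+|\eta|^{2\beta}g_B+q^*\delta, \]
where $\delta\in\mathcal D(T_j)$ is given by Proposition \ref{prop:glue}. Since $q$ is smooth, (D2) shows that $q^*\delta$ is locally of the form $D\xi$ for a smooth base field $\xi$, also at the points where $\eta=0$.

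For each pair $(j,d)$ that occurs, fix $r_0$ smaller than the radius of the $\eta$-disk, and fix $m$ and $w$ as in Lemma \ref{lem:smooth}. Replace the tensor above by
\[ m+w\,g_B+q^*\delta. \]
Two choices of $\eta$ differ by a locally constant rotation, and $m$ and $w$ are invariant under rotations. So this formula defines a smooth tensor on all of $q^{-1}(T_j)$. It is admissible, and it agrees with $q^*k^\circ$ where $|\eta|\geq r_0$. We thus obtain an admissible tensor on $X$.

The induced metric on each fiber has nonpositive curvature, and has negative curvature at the points $\eta=0$. Hence the fibers have negative Euler characteristic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Combine Proposition \ref{prop:admissible} with Lemma \ref{lem:collapse}.
\end{proof}

\section{Existence of a linear family} \label{sec:family}

In this section we prove the following theorem and then deduce Theorem \ref{thm:main}.

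\begin{theorem} \label{thm:family}
There is a linear family of cone spheres, with six angles equal to $4\pi/3$, over a closed oriented hyperbolic surface $B$. Moreover, the bundle $E^\circ\rightarrow B$ has a section.
\end{theorem}

\textbf{Lattice construction:} We use the following model of the lattice of Section \ref{subsec:DM}:
\[ \Lambda=\Big\{a\in\Eis^4:\ \sum_{k=1}^4a_k\in\theta\Eis\Big\},\qquad h(a,a')=\sum_ka_k\ol{a_k'}-\frac13\Big(\sum_ka_k\Big)\Big(\sum_k\ol{a_k'}\Big). \]
Since $|\theta|^2=3$, the form $h$ takes values in $\Eis$ on $\Lambda$. The four vectors
\[ (1-\ol\omega,\,1-\ol\omega,\,1,\,-\ol\omega),\quad(1,-\omega,0,0),\quad(1,-\ol\omega,0,0),\quad(1+\omega,\,1+\omega,\,1,\,\omega) \]
lie in $\Lambda$ and have Gram matrix $\operatorname{diag}(-1,1,1,1)$. By integrality of $h$ they form a basis, as required.

On $\Lambda_\CC=\CC^4$ introduce the coordinates
\begin{align*}
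y_0&=(a_1+a_2+a_3+a_4)/\theta, & y_1&=a_1+a_2-a_3-a_4,\\
y_2&=a_1-a_2+a_3-a_4, & y_3&=a_1-a_2-a_3+a_4.
\end{align*}
Then
\[ h(a,a)=\tfrac14\left(-|y_0|^2+|y_1|^2+|y_2|^2+|y_3|^2\right). \]
If $a\in\Lambda$, then every $y_k$ lies in $\Eis$. Since $\theta\equiv1\pmod2$ and $\theta y_0+y_1+y_2+y_3=4a_1$, we also have
\begin{equation} \label{eq:congruences}
y_0\equiv y_1\equiv y_2\equiv y_3\pmod2,\qquad \theta y_0+y_1+y_2+y_3\equiv0\pmod4.
\end{equation}

Let $W\subset\Lambda_\CC$ be the real subspace of vectors of the form
\begin{equation} \label{eq:W}
(y_0,y_1,y_2,y_3)=(n_0,\ n_1,\ \omega n_2,\ \omega\theta n_3),\qquad n_0,\ldots,n_3\in\R.
\end{equation}
Then $\Lambda_\CC=W\oplus iW$, and $h$ restricts on $W$ to the real form $\frac14(-n_0^2+n_1^2+n_2^2+3n_3^2)$ of signature $(3,1)$. The complex quadratic form on $\Lambda_\CC$ that extends this real form is
\[ Q=\tfrac14\left(-y_0^2+y_1^2+\omega y_2^2-\omega y_3^2\right). \]

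\begin{lemma} \label{lem:arithmetic}
\begin{enumerate}
\item If $r$ is a root, then $Q(r)$ is a nonzero element of $\Eis$.
\item If $a\in\Lambda\cap W$, then $h(a,a)\in4\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (\ref{eq:congruences}), the squares $y_k^2$ are all congruent modulo $4$, so $Q(r)\in\Eis$. Now reduce to $\Eis/\theta\Eis=\mathbb F_3$. In this field $\omega=1$ and $4=1$, and complex conjugation acts trivially. Thus
\[ Q(r)\equiv-y_0^2+y_1^2+y_2^2-y_3^2\equiv h(r,r)-2y_3^2\equiv1+y_3^2\pmod\theta. \]
This is nonzero because $-1$ is not a square in $\mathbb F_3$.

(2) Write $a$ as in (\ref{eq:W}). The $n_k$ are integers, because $\Eis\cap\R=\Z$ and $\Eis\cap\theta\R=\theta\Z$. By (\ref{eq:congruences}) we have $n_0=n_1=\omega n_2=\omega n_3$ in $\Eis/2\Eis=\mathbb F_4$. Since $\mathbb F_2\cap\omega\mathbb F_2=0$, it follows that $n_k=2m_k$ with $m_k\in\Z$. Dividing the second congruence in (\ref{eq:congruences}) by $2$ gives
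\[ (m_0+m_1)+\omega(m_2+m_3)\equiv0\pmod2. \]
So $m_0\equiv m_1$ and $m_2\equiv m_3$ modulo $2$. Therefore $h(a,a)=-m_0^2+m_1^2+m_2^2+3m_3^2$ is divisible by $4$.
\end{proof}

\begin{proposition} \label{prop:avoid}
No negative vector of $W$ is orthogonal to a root. That is, the real hyperbolic $3$-space determined by $W$ is disjoint from $\mathcal H$.
\end{proposition}

\begin{proof}
Suppose that $x\in W$ is negative and that $h(r,x)=0$ for a root $r$. Write $r=r_1+ir_2$ with $r_1,r_2\in W$, and put $h_{jk}=h(r_j,r_k)\in\R$. Both $r_1$ and $r_2$ lie in the orthogonal complement of $x$ in $W$, which is positive definite. We have
\[ 1=h(r,r)=h_{11}+h_{22}\qquad\text{and}\qquad Q(r)=h_{11}-h_{22}+2ih_{12}. \]
By the Cauchy--Schwarz inequality,
\[ |Q(r)|^2=1-4\left(h_{11}h_{22}-h_{12}^2\right)\leq1, \]
with equality only if $r_1$ and $r_2$ are linearly dependent. Lemma \ref{lem:arithmetic}(1) forces equality, and shows that $Q(r)$ is a unit of $\Eis$.

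After multiplying $r$ by a power of $\omega$, we may assume that $Q(r)=\pm1$. Since $r_1$ and $r_2$ are dependent, $r=cr'$ with $|c|=1$, $r'\in W$, and $h(r',r')=1$. Then $c^2=Q(r)=\pm1$, so $r\in W$ or $r\in iW$. In the first case $r$ is a vector of $\Lambda\cap W$ of norm $1$. In the second case $\theta r$ is a vector of $\Lambda\cap W$ of norm $3$. Both contradict Lemma \ref{lem:arithmetic}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Let $\Gamma$ and $\mu$ be as in Theorem \ref{thm:DM}. We construct in turn the base, the sections, and the flat coordinates.

\medskip

\noindent\textbf{The base.} Let $e_0,e_1,e_2,e_3\in W$ be the vectors whose coordinates $(n_0,\ldots,n_3)$ are
\[ (3,1,0,0),\qquad(0,0,2,0),\qquad(0,0,0,2),\qquad(1,3,0,0). \]
They lie in $\Lambda\otimes\Q$, are pairwise orthogonal, and have norms $-2,1,3,2$. Let $V\cong\R^{2,1}$ be the real span of $e_0,e_1,e_2$, and let $\Hy\subset V$ be a sheet of the hyperboloid $h(x,x)=-1$.

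The form $-2x_0^2+x_1^2+3x_2^2$ has no nontrivial rational zero, since reduction modulo $3$ shows that every integer zero is divisible by $3$. Its group of integral isometries in $\mathrm{SO}_0(V)$ is therefore a cocompact Fuchsian group. Extend each element of this group to a complex linear isometry of $\Lambda_\CC$ that fixes $e_3$. The extended group preserves $\bigoplus_k\Eis e_k$, which is commensurable with $\Lambda$, so a finite index subgroup preserves $\Lambda$. Passing to a further subgroup of finite index, we obtain a torsion-free group $\Pi<\Gamma$ that acts cocompactly on $\Hy$. Put $B=\Hy/\Pi$.

\medskip

\noindent\textbf{The sections.} By Proposition \ref{prop:avoid}, the point $p(x)=\mu(\CC x)\in\mathcal M$ is defined for every $x\in\Hy$. The map $p$ is smooth and $\Pi$-invariant, so its six coordinates are smooth maps $p_j:B\rightarrow S^2$. Let $\Sigma_j$ be the graph of $p_j$. These graphs are pairwise disjoint. Since $B$ is compact and $p_4=0$, the other five maps stay a definite distance from $0$. Any sufficiently small nonzero constant therefore gives a section of $E^\circ\rightarrow B$.

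\medskip

\noindent\textbf{The flat coordinates.} Let $U\subset B$ be a small disk. Choose a lift of $U$ to $\Hy$ and a trivialization as in Theorem \ref{thm:DM}. There is a unique smooth function $b:U\rightarrow\CC^*$ such that the class of the form
\[ \Psi_x=b(x)\,\psi_{p(x)} \]
corresponds to the vector $x\in V\subset\Lambda_\CC$.

\medskip

\noindent\textit{Claim 1: Changing the lift or the trivialization multiplies $\Psi$ by a locally constant factor of modulus one.}

\textit{Proof of Claim 1:} If we move the lift by $\gamma\in\Pi$ and compose the trivialization with $\gamma$, then $\Psi$ is unchanged. So we may keep the lift fixed. Two trivializations differ locally by a constant isometry $A$ of $\Lambda_\CC$, and the corresponding functions satisfy $Ax=(b(x)/b'(x))\,x$. The continuous function $b/b'$ takes values in the finite set of eigenvalues of $A$, so it is locally constant. It has modulus one because $h(Ax,Ax)=h(x,x)\neq0$.

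\medskip

\noindent\textit{Claim 2: Let $\gamma_x$ be a path in $C_{p(x)}$ that joins two ramification points and varies continuously with $x$. Then $x\mapsto\int_{\gamma_x}\Psi_x$ is linear.}

\textit{Proof of Claim 2:} Let $\tau$ be the deck transformation with $\tau^*\psi_p=\omega\psi_p$. It fixes the ramification points, so $\gamma_x-\tau\gamma_x$ is a cycle whose homology class is locally constant in $x$. In the flat trivialization, integration over this cycle is a fixed linear functional on $\Lambda_\CC$. Its value on $x$ is $(1-\omega)\int_{\gamma_x}\Psi_x$, which proves the claim.

\medskip

We take as flat coordinates all locally defined functions on $E^\circ$ of the form
\[ z(x,u)=c\int_{p_j(x)}^u\Psi_x. \]
Here $c$ is a constant of modulus one, and we integrate along a continuously varying path in $C_{p(x)}$ from the point over $p_j(x)$ to a point over $u$. Such a function is smooth, and it is holomorphic in $u$ with nonzero derivative. So $(\pi,z)$ is a local diffeomorphism.

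Let $z$ and $z'$ be two flat coordinates near a point. By Claim 1 we may assume that they use the same $\Psi$. After applying a deck transformation to one of the paths, we may assume that the two paths have the same endpoint. Both adjustments change only the constants $c$. Then, for a suitable constant $c''$ of modulus one, $z'-c''z$ is a constant multiple of an integral as in Claim 2. This proves (L1).

For (L2), put $s=u-p_j(x)$ if $j\leq5$, and $s=1/u$ if $j=6$. Near $s=0$, the form $\Psi_x$ is $s^{-1/3}ds$ times a nonvanishing function that is smooth in $(x,s)$ and holomorphic in $s$. Integrating along short paths gives
\[ \int_{p_j(x)}^u\Psi_x=s^{2/3}F(x,s), \]
where $F$ is smooth, holomorphic in $s$, and nonzero at $s=0$. Hence $\zeta=sF(x,s)^{3/2}$ is a smooth fiber coordinate near $\Sigma_j$, and the branches of $\zeta^{2/3}$ are flat coordinates. By Claim 1, changing any of our choices multiplies $\zeta$ by a locally constant factor of modulus one. Since $B$ is compact, for small $\epsilon$ the sets $\{|\zeta|<\epsilon\}$ fit together to form the required flat disk bundle $T_j$, with $\alpha_j=2/3$.
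\end{proof}

It remains to choose a branched cover.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the family of Theorem \ref{thm:family}, and let $F^\circ$ be a fiber of $E^\circ\rightarrow B$. It is a sphere with six punctures. Since $B$ is aspherical and the bundle has a section,
\[ \pi_1(E^\circ)=\pi_1(F^\circ)\rtimes\Pi. \]
Let $S_2\rightarrow S^2$ be the double cover branched over the six punctures, and precompose it with a connected unbranched cover $S_g\rightarrow S_2$ of degree $g-1$. The composite has local degree $2$ at every preimage of a puncture. Over $F^\circ$ it is the covering associated to a finite index subgroup $J<\pi_1(F^\circ)$.

The group $\pi_1(F^\circ)$ has finitely many subgroups of each index, so some finite index subgroup $\Pi'<\Pi$ normalizes $J$. Replace $B$ by $\Hy/\Pi'$ and pull back the family. Let $X^\circ\rightarrow E^\circ$ be the finite cover associated to $J\rtimes\Pi'$. Then $X^\circ\rightarrow B$ is a bundle whose fiber is the cover of $F^\circ$ associated to $J$.

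Over a small disk $U\subset B$, each component of the preimage of $T_j-\Sigma_j$ is a connected double cover of the product of $U$ with a punctured disk. It therefore has a fiber coordinate $\eta$ with $\eta^2=\zeta$. Two such coordinates differ by a locally constant rotation, so we can fill in the sets $\{\eta=0\}$ to obtain a closed smooth $4$-manifold $X$. The projection $X\rightarrow B$ is a proper submersion with fiber $S_g$, hence a smooth bundle. Its fibers are oriented by their maps to $S^2$.

By construction, $X$ is a branched cover of a linear family, and all its cone angles equal $8\pi/3>2\pi$. By Theorem \ref{thm:criterion}, it admits a metric with negative curvature operator.
\end{proof}

\begin{remark} \label{rem:SW}
It is expected that no surface bundle over a surface is real hyperbolic, because the Seiberg--Witten invariants of closed hyperbolic $4$-manifolds are conjectured to vanish \cite{LeBrun,Reid}. Theorem \ref{thm:main} shows that negativity of the curvature operator cannot imply this vanishing. Indeed, take $g=2$. Then $X$ is symplectic \cite{ThurstonSymp} and has signature zero \cite{Meyer}. Since $\chi(X)\geq4$ and $b_1(X)\geq4$, we have $b_2^+(X)\geq5$. So $X$ has a nonzero Seiberg--Witten invariant by Taubes' theorem \cite{Taubes}.
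\end{remark}

\section{Boundary maps for the base and fiber groups} \label{sec:boundary}

We finish by deriving the consequences for boundaries.

\begin{proof}[Proof of Corollary \ref{cor:boundary}]
Since $X$ is a closed negatively curved $4$-manifold, $\pi_1(X)$ is Gromov hyperbolic with boundary $S^3$.

(1) By Theorem \ref{thm:FM}, the monodromy $\phi$ has finite kernel and convex cocompact image. As $\pi_1(B)$ is torsion-free, $\phi$ is injective. The orbit map $\pi_1(B)\rightarrow\mathcal C(S_g)$ is thus a quasi-isometric embedding of hyperbolic spaces, and extends continuously to an injection of Gromov boundaries. By the two facts in Section \ref{subsec:cc}, we obtain an injective map $\partial\phi:\partial\pi_1(B)\rightarrow\partial\Mod(S_g)$ such that $\phi(\gamma_n)\rightarrow\partial\phi(x)$ whenever $\gamma_n\in\pi_1(B)$ and $\gamma_n\rightarrow x\in\partial\pi_1(B)$. This implies that $\partial\phi$ is a continuous extension of $\phi$; see \cite[Section 2.8]{Mousley}.

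(2) Mitra \cite{Mitra} proved that the inclusion of a nonelementary hyperbolic normal subgroup in a hyperbolic group extends continuously to the Gromov boundaries. Apply this to $\pi_1(S_g)<\pi_1(X)$. The image of the extension is the limit set of $\pi_1(S_g)$. This set is closed, nonempty, and invariant under $\pi_1(X)$, so it is all of $S^3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACT} D.~Allcock, J.~A. Carlson, and D.~Toledo. Hyperbolic geometry and the moduli space of real binary sextics. In \textit{Arithmetic and geometry around hypergeometric functions}, Progr. Math. 260, Birkh\"auser, 2007.

\bibitem{CLM} M.~Clay, C.~J. Leininger, and J.~Mangahas. The geometry of right-angled Artin subgroups of mapping class groups. \textit{Groups Geom. Dyn.} 6, 2012.

\bibitem{Danciger} J.~Danciger. A geometric transition from hyperbolic to anti-de Sitter geometry. \textit{Geom. Topol.} 17, 2013.

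\bibitem{DJ} M.~W. Davis and T.~Januszkiewicz. Hyperbolization of polyhedra. \textit{J. Differential Geom.} 34, 1991.

\bibitem{DM} P.~Deligne and G.~D. Mostow. Monodromy of hypergeometric functions and non-lattice integral monodromy. \textit{Publ. Math. IH\'ES} 63, 1986.

\bibitem{DDLRS} S.~Dowdall, M.~G. Durham, C.~J. Leininger, J.~Russell, and A.~Sisto. Hierarchically hyperbolic surface-by-surface groups. arXiv:2609.40240.

\bibitem{DHS} M.~G. Durham, M.~F. Hagen, and A.~Sisto. Boundaries and automorphisms of hierarchically hyperbolic spaces. \textit{Geom. Topol.} 21, 2017.

\bibitem{FM} B.~Farb and L.~Mosher. Convex cocompact subgroups of mapping class groups. \textit{Geom. Topol.} 6, 2002.

\bibitem{GT} M.~Gromov and W.~Thurston. Pinching constants for hyperbolic manifolds. \textit{Invent. Math.} 89, 1987.

\bibitem{Ham} U.~Hamenst\"adt. Word hyperbolic extensions of surface groups. arXiv:math/0505244.

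\bibitem{HPS} M.~Heusener, J.~Porti, and E.~Su\'arez. Regenerating singular hyperbolic structures from Sol. \textit{J. Differential Geom.} 59, 2001.

\bibitem{Hodgson} C.~D. Hodgson. \textit{Degeneration and regeneration of geometric structures on three-manifolds}. PhD thesis, Princeton University, 1986.

\bibitem{KLshadows} A.~E. Kent and C.~J. Leininger. Shadows of mapping class groups: capturing convex cocompactness. \textit{Geom. Funct. Anal.} 18, 2008.

\bibitem{KL} A.~E. Kent and C.~J. Leininger. Atoroidal surface bundles. arXiv:2405.12067.

\bibitem{LeBrun} C.~LeBrun. Hyperbolic manifolds, harmonic forms, and Seiberg--Witten invariants. \textit{Geom. Dedicata} 91, 2002.

\bibitem{Meyer} W.~Meyer. Die Signatur von Fl\"achenb\"undeln. \textit{Math. Ann.} 201, 1973.

\bibitem{Mitra} M.~Mitra. Cannon--Thurston maps for hyperbolic group extensions. \textit{Topology} 37, 1998.

\bibitem{Mousley} S.~C. Mousley. Non-existence of boundary maps for some hierarchically hyperbolic spaces. \textit{Algebr. Geom. Topol.} 18, 2018.

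\bibitem{Porti} J.~Porti. Regenerating hyperbolic cone 3-manifolds from dimension 2. arXiv:1003.2494.

\bibitem{Reid} A.~W. Reid. Surface subgroups of mapping class groups. In \textit{Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.

\bibitem{Taubes} C.~H. Taubes. The Seiberg--Witten invariants and symplectic forms. \textit{Math. Res. Lett.} 1, 1994.

\bibitem{ThurstonSymp} W.~P. Thurston. Some simple examples of symplectic manifolds. \textit{Proc. Amer. Math. Soc.} 55, 1976.

\bibitem{Thurston} W.~P. Thurston. Shapes of polyhedra and triangulations of the sphere. In \textit{The Epstein birthday schrift}, Geom. Topol. Monogr. 1, 1998.

\end{thebibliography}

\end{document}
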